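\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{condition}{Condition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\dimA}{\dim_{\rm A}}
\newcommand{\eps}{\varepsilon}
\newcommand{\pf}{\noindent\textbf{Proof.} }
\newcommand{\fin}{\hfill$\Box$\medskip}

\begin{document}

\title{Self-similar sets, arbitrary sets and the Palis conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent Let $K$ be a self-similar subset of the line, and let $A$ be a
set of which only the dimensions are known. When does $A-\lambda K$
contain an interval? The Palis conjecture suggests that this should
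typically happen once $\dim A+\dim K>1$. We prove this for \emph{every}
Ahlfors regular set $A$, provided that two contraction ratios of $K$ have
incommensurable logarithms. The exceptional $\lambda$ form a set of
dimension at most $2-\dim A-\dim K$. For an arbitrary self-similar $K$ and
an \emph{arbitrary Borel set} $A$ we obtain an interval for almost every
$\lambda$ as soon as $\dim A>1-(\dim K)^2/4$. Both results come from a new
condition under which incidences between points and lines cancel at a power
rate. The self-similarity of $K$ cannot be weakened to Ahlfors regularity.
\end{abstract}

\section{Introduction}

Palis conjectured that the algebraic difference of two generic dynamically
defined Cantor sets contains an interval if their Hausdorff dimensions add
up to more than one \cite{PT}. For two independent copies of correlated
fractal percolation this was settled by Dekking and Don \cite{DD}, who used
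the randomness of both sets to produce the interval. Positive measure is
much easier to get. By Marstrand's theorem \cite{Ma}, the inequality
$\dim A+\dim K>1$ implies that $A-\lambda K$ has positive Lebesgue measure
for almost every $\lambda$, whatever the Borel sets $A$ and $K$ are.

Our goal is to find out how much structure is needed to pass from positive
measure to an interval. We show that self-similarity of \emph{one} of the
two sets can do this, with no dynamics or randomness in the other set and
no perturbation of either. The main result is Theorem~\ref{main} in
Section~\ref{sec:interval}. It has two principal cases.

\begin{itemize}
\item Let $K$ be self-similar, with two contraction ratios whose logarithms
are incommensurable. Let $A$ be any Ahlfors regular set with
$\dim A+\dim K>1$. Then $A-\lambda K$ contains an interval for all
$\lambda$ outside a set of dimension at most $2-\dim A-\dim K$.
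\item Let $K$ be any self-similar set, and let $A$ be any Borel set with
$\dim A>1-(\dim K)^2/4$. Then $A-\lambda K$ contains an interval for almost
every $\lambda$.
\end{itemize}

The first statement reaches the threshold predicted by Palis. The second
applies, for instance, to the middle-third Cantor set and all Borel sets of
dimension larger than $0.901$. The heart of the proof is the cancellation
estimate of Lemma~\ref{key}. Section~\ref{sec:obstructions} shows that the
first statement fails if both sets are merely Ahlfors regular, and
Section~\ref{sec:random} applies it to random Cantor sets with arbitrary
dependence.

\section{Differences of Cantor sets}

In this section we fix the terminology, recall what is known, and translate
the problem into one about points and lines.

\subsection{Self-similar sets and regular sets}

We write $\dim$ for Hausdorff dimension. The \emph{Assouad dimension}
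$\dimA A$ of $A\subseteq\R$ is the infimum of the exponents $a'$ with the
following property: for some $C$, all intervals $I$ and all
$0<\varrho\le|I|\le1$, the set $A\cap I$ can be covered by
$C(|I|/\varrho)^{a'}$ intervals of length $\varrho$. Always
$\dim A\le\dimA A\le1$.

A finite non-zero measure $\mu$ is \emph{$s$-Frostman} if
$\mu(B(p,\varrho))\le C\varrho^s$ for all balls. Its \emph{Frostman
constant} is the larger of $C$ and the total mass. By Frostman's lemma, a
Borel set of dimension larger than $s$ has a compact subset carrying such a
measure. A compact set $A$ is \emph{Ahlfors regular} if it carries a
measure for which the balls centred in $A$ of radius $\varrho\le1$ have
mass comparable to $\varrho^a$. Then $\dim A=\dimA A=a$. The dynamically
defined Cantor sets of class $C^{1+\eps}$ are of this kind.

A \emph{self-similar set} is the attractor $K$ of a finite family $\Phi$ of
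maps $y\mapsto r_iy+t_i$ with $0<|r_i|<1$. We exclude singletons, and we
allow any overlaps. The box dimension of $K$ equals $\dim K$ \cite{F89}. We
call $K$ \emph{non-lattice} if $\log|r_i|/\log|r_j|$ is irrational for some
$i,j$. This holds for almost every choice of the ratios.

\subsection{Correlated fractal percolation}

To construct an $M$-adic random Cantor set $F$, cut $[0,1]$ into $M$ equal
intervals and keep a random subfamily, chosen according to a \emph{joint
survival distribution}. Repeat this independently in all surviving
intervals, and take the limit. In correlated fractal percolation, or $m$
out of $M$ percolation, the subfamily is either empty or a uniformly chosen
family of $m$ intervals. If it is never empty, then every realization is
Ahlfors regular of dimension $\log m/\log M$.

\subsection{Algebraic differences of sets}\label{sub:known}

We study $A-\lambda K=\{z-\lambda y: z\in A,\ y\in K\}$ and the
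\emph{exceptional set}
$$\cE(A,K)=\{\lambda\in\R:\ A-\lambda K \text{ contains no interval}\}.$$
If $K$ is self-similar, then $\dim(A-\lambda K)\le\dim A+\dim K$. So
$\cE(A,K)=\R$ when $\dim A+\dim K<1$.

For random sets, the following theorem builds on \cite{DS} and \cite{DK}.

\begin{theorem}[\cite{DD}]
Let $F_1,F_2$ be independent copies of correlated fractal percolation, in
which each subinterval survives with probability $p$. If $Mp^2>1$, then
almost surely $F_1-F_2$ is empty or contains an interval. If $Mp^2\le1$,
then almost surely it contains no interval.
\end{theorem}

Shmerkin and Suomala \cite{ShSu} obtain intervals in the sum of a fixed set
$A$ and a suitable random set. There the exceptional event depends on $A$.
For deterministic sets, Moreira and Yoccoz \cite{MY} proved the Palis
conjecture for an open and dense set of non-linear Cantor sets. Takahashi
\cite{T} created intervals in sums of self-similar sets by perturbations
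that may increase the number of maps. Both arguments need many independent
perturbation parameters.

With $\lambda$ as the only parameter, the results known near the threshold
concern measure. Falconer \cite{F82} showed that $A-\lambda K$ has positive
measure outside a set of $\lambda$ of dimension at most
$2-\dim A-\dim K$, when this number is less than one. For two self-similar
sets the bound can be replaced by zero \cite{ShSo}; see \cite{ARW} for
recent results on absolute continuity. We know of no earlier theorem that
gives intervals down to the threshold for a fixed self-similar $K$ and all
regular sets $A$.

\subsection{The geometry of the algebraic difference}

Points of the plane are written $p=(y,z)$. The line $z=x+\lambda y$ is
identified with $\ell=(x,\lambda)\in\R^2$, and
$$u(p,\ell)=z-x-\lambda y$$
is the \emph{offset} of $p$ from $\ell$. Thus $x\in A-\lambda K$ exactly
when the line $(x,\lambda)$ meets $K\times A$.

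Suppose that $K$ contains a sumset $K_1+K_2$, and that $x$ lies in a gap of
$A-\lambda K$. Then all the lines $(x+\lambda y_2,\lambda)$ with
$y_2\in K_2$ miss $K_1\times A$. Hence one gap for each $\lambda$ in a set
of dimension $\eta$ yields a family of lines of dimension $\eta+\dim K_2$
that miss $K_1\times A$.

\subsection{Rough sketch of the proof}

Let points be drawn from an $s$-Frostman measure and lines from a
$t$-Frostman measure. We want the offset to have a continuous density. The
classical $L^2$ argument behind \cite{F82} needs $s+t>3$. We improve this
to $(s-1)/\beta+t>2$ when the set of points meets every line in a set that
is at most $\beta$-dimensional at all scales. The reason is that, at each
scale where such a fibre branches, a slight rotation of the line moves the
branches out of phase. If $\beta$ is close to $s-1$, then $t>1$ suffices,
and the summand $K_2$ provides this. It remains to select a large part of
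$K_1\times A$ with thin fibres, and for this we use the incommensurable
ratios.

Gaining a factor at every scale from the oscillation of $e^{i\lambda y}$ is
the mechanism of Dolgopyat's method, as used by Dyatlov and Jin \cite{DJ}.
The closest result in projection theory is due to Cohen, Shmerkin, Wang and
Zakharov \cite{CSWZ}: Marstrand's dimension formula holds for almost every
direction with respect to a uniformly perfect measure. We do not use it,
since we need power cancellation, and fibres that vary with the line.
Splitting the digits of a self-similar set into two summands is a standard
device, see for instance \cite{Sh}. The passage to a homogeneous subsystem,
and the combination of an irrational ratio with Marstrand's estimate in
blocks, go back to Peres and Shmerkin \cite{PS}.

\subsection{Higher order Cantor sets}\label{sub:high}

Translating $K$, or scaling $A$ and $K$ by a common factor, does not change
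$\cE(A,K)$. We call $K$ \emph{normalized} if its convex hull is
$[0,\frac12]$.

\begin{lemma}\label{split}
Let $K$ be normalized, and write $\dim K=d_1^\circ+d_2^\circ$ with
$d_i^\circ>0$. There are $r\in(0,1)$ and finite sets
$D_1,D_2\subset[0,\frac12]$ such that
\begin{enumerate}
\item for $(e,e')\in D_1\times D_2$, the map $y\mapsto ry+e+e'$ is a
composition of maps from $\Phi$;
\item the maps of different pairs send $[0,\frac12]$ to disjoint intervals;
\item the numbers $d_i=\log\#D_i/\log(1/r)$ are as close to $d_i^\circ$ as
we wish.
\end{enumerate}
\end{lemma}

\pf Let $d=\dim K$, let $\eps>0$, and let $\varrho$ be small. Stop
composing maps from $\Phi$ when the modulus of the ratio first drops below
$\varrho$. The resulting images of $[0,\frac12]$ cover $K$, so a maximal
disjoint subfamily has at least $\varrho^{-d+\eps}$ members. The number of
different ratios is bounded by a power of $\log(1/\varrho)$. Hence at least
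$\varrho^{-d+2\eps}$ of these maps have the same ratio. After composing
them in pairs we have maps $y\mapsto r_0y+e$, $e\in D_0$, with $r_0>0$ and
disjoint images. Here $D_0\subset K$ because $0\in K$, and
$d_0=\log\#D_0/\log(1/r_0)$ lies in $[d-O(\eps),d]$. Take
$r=r_0^{k_1+k_2}$ and
$$D_1=\Big\{\sum_{0\le n<k_1}r_0^ne_n\Big\},\qquad
D_2=\Big\{\sum_{k_1\le n<k_1+k_2}r_0^ne_n\Big\}\qquad(e_n\in D_0).$$
Then (1) and (2) hold, and $d_i=d_0k_i/(k_1+k_2)$. \fin

By (2), two sums $\sum r^ne_n$ with digits in $D_i$ that first differ in
position $n$ are at least $cr^n$ apart. So the sets
$K_i=\{\sum_{n\ge0}r^ne_n:e_n\in D_i\}$ are Ahlfors regular of dimension
$d_i$, and $K_1+K_2\subseteq K$. The $L$th order digit sets
$D_i^{(L)}=\{\sum_{n<L}r^ne_n:e_n\in D_i\}$ satisfy the lemma with $r^L$ in
place of $r$ and with the same $d_i$. Moreover, for intervals $I$ with
$|I|\ge r^L$,
\begin{equation}\label{digits}
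\#(D_i^{(L)}\cap I)\le C(|I|/r^L)^{d_i},
\end{equation}
where $C$ does not depend on $L$.

\section{Two obstructions}\label{sec:obstructions}

Can regularity of both sets replace self-similarity of one? It cannot, even
for dimensions close to one.

\begin{proposition}\label{tworegular}
Let $M$ be large and $m=\lfloor M/10\rfloor$. There are non-empty
realizations $A_1,A_2$ of $m$ out of $M$ percolation such that
$A_1-\lambda A_2$ contains no interval for almost every $\lambda\in[1,2]$.
\end{proposition}

\pf Let $(x_n)_{n\ge1}$ list every rational infinitely often. Put
$h_n=M^{-n-1/2}$ and
$$S_n(x)=\{z>x:\ {\rm dist}(\log(z-x),h_n\Z)\le h_n/10\}.$$
Consider an $M$-adic interval of length $M^{-n}$ that meets $[x+1,x+4]$.
Inside it, $S_n(x)$ has density close to $1/5$ and consists of intervals of
length comparable to $h_n$. So at least $m$ of its $M$ subintervals lie in
$S_n(x)$. When such an interval is subdivided, we keep $m$ of these
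subintervals, with $x=x_n$ for $A_1$ and $x=-1$ for $A_2$. All other
choices are arbitrary.

Suppose that $x=z-\lambda(y+1)$ with $x\in\Q$, $z\in A_1$, $y\in A_2$ and
$\lambda\in[1,2]$. Then $z-x\in[1,4]$, and
$\log\lambda=\log(z-x)-\log(y+1)$ is within $h_n/5$ of $h_n\Z$ whenever
$x_n=x$. By the Lebesgue density theorem these $\lambda$ form a null set.
So for almost every $\lambda\in[1,2]$ the dense set $\Q+\lambda$ misses
$A_1-\lambda A_2$. \fin

Exceptional parameters cannot be avoided either.

\begin{proposition}\label{lower}
For every self-similar set $K$ there is a Borel set $A$ of full Lebesgue
measure with $\dim\cE(A,K)\ge1-\dim K$.
\end{proposition}

\pf We may assume $\dim K<1$. Let $\Lambda$ be a countable union of compact
sets $\Lambda_n$ with $\dim\Lambda_n<1-\dim K=\dim\Lambda$. Each set of
products $\Lambda_nK$ has dimension at most $\dim\Lambda_n+\dim K<1$. So
$A=\R\setminus(\Q+\Lambda K)$ has full measure. For $\lambda\in\Lambda$ the
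set $A-\lambda K$ contains no rational number. \fin

\section{The thin fibre condition}\label{sec:TFC}

We now introduce the condition that limits how fast a planar set can branch
along a line. No self-similarity is involved in this section.

\begin{condition}
Let $\beta>0$ and let $\Lambda$ be a bounded open interval. A bounded Borel
set $E\subset[0,1)\times\R$ satisfies the \emph{thin fibre condition}
{\rm TFC}$(\beta)$ over $\Lambda$ if there is a constant $C_0$ with the
following property. For all $\ell\in\R\times\Lambda$, all intervals $J$ and
all $0<\varrho\le|J|\le1$, the set
$$\{y\in J:\ |u(p,\ell)|\le\varrho\text{ for some }p=(y,z)\in E\}$$
can be covered by $C_0(|J|/\varrho)^\beta$ intervals of length $\varrho$.
\end{condition}

For example, $K_1\times A$ satisfies TFC$(d_1)$ for every bounded Borel set
$A$. Throughout this section
$$\alpha=1+1/\beta.$$
We begin with two lemmas on finite sums.

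\begin{lemma}\label{jensen}
Let $q>\alpha$. Let $(a_y)$ be finitely many complex numbers with
$S=\sum|a_y|>0$, let $U_y>0$, and let $U\ge\sum U_y$. If
$H=-\sum P_y\log P_y$ is the entropy of $P_y=|a_y|/S$, then
$$S^qU^{\alpha-q}\le e^{H/\beta}\sum_y|a_y|^qU_y^{\alpha-q}.$$
\end{lemma}

\pf The sum on the right equals
$$S^qU^{\alpha-q}\sum_yP_y\cdot P_y^{1/\beta}(P_yU/U_y)^{q-\alpha}.$$
By Jensen's inequality the last sum is at least
$$\exp\Big(-H/\beta+(q-\alpha)\sum_yP_y\log(P_yU/U_y)\Big).$$
Here $\sum P_y\log(P_yU/U_y)\ge0$, because $\sum U_y/U\le1$. \fin

For a thin set of frequencies, oscillation removes the factor
$e^{H/\beta}$ almost entirely.

\begin{lemma}\label{osc}
Fix $\beta$, $C_1\ge1$ and an integer $k\ge1$. For every sufficiently large
integer $B$ the following holds with $M=B^k$ and $q=B^8$. Let
$Y\subseteq\{0,\frac1M,\dots,\frac{M-1}M\}$. Suppose that for $0\le j<k$,
every half-open $B$-adic interval of length $B^{-j}$ has at most
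$C_1B^\beta$ $B$-adic subintervals of length $B^{-j-1}$ that meet $Y$. Then
for $(a_y)_{y\in Y}$, $U_y$ and $U$ as in Lemma~\ref{jensen}, and for
$M/q\le|T|\le4M/q$,
$$\frac1T\int_0^T\Big|\sum_{y\in Y}a_ye^{ivy}\Big|^qU^{\alpha-q}\,dv
\le B^9\sum_{y\in Y}|a_y|^qU_y^{\alpha-q}.$$
\end{lemma}

\pf By conjugation we may assume $T>0$. Write $a_y=SP_yc_y$ with
$|c_y|=1$, and put $g(v)=\sum P_yc_ye^{ivy}$. By Lemma~\ref{jensen} it is
enough to show that the mean of $|g|^q$ over $[0,T]$ is at most
$B^9e^{-H/\beta}$.

Let $y$ be random with law $P$. Then $H=H_0+\dots+H_{k-1}$, where $H_j$ is
the entropy of the $(j+1)$st $B$-adic digit of $y$ given the first $j$
digits. Say that $j$ is \emph{branching} if $H_j\ge2$, and let $k_1$ be the
number of branching $j$. Since $H_j\le\log(C_1B^\beta)$, we have
$H\le2k+k_1\log(C_1B^\beta)$. Hence
\begin{equation}\label{k1}
B^{-k_1}\le Ce^{-H/\beta},
\end{equation}
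with $C$ independent of $B$.

Let $j$ be branching. Let $y'$ have the same first $j$ digits as $y$, and
be a conditionally independent copy of $y$ given these digits. Given the
digits, pick a most likely subinterval of length $B^{-j-1}$, and let $\pi$
be the conditional mass outside this subinterval and its two neighbours.
The conditional entropy of the next digit is at most $\log6+\pi\log B$.
Thus $\E\pi\ge(2-\log6)/\log B$, and for large $B$
$$\bP(|y-y'|\ge B^{-j-1})\ge\E\pi/B\ge B^{-2}.$$
If $B^{j-1}\le v\le B^j$, then $B^{-2}\le|v(y-y')|\le1$ on this event.
Therefore
\begin{equation}\label{var}
\E|e^{ivy}-e^{ivy'}|^2\ge B^{-6}/4\qquad\text{for }B^{j-1}\le v\le B^j.
\end{equation}

Now let $V=\{v\in[0,M]:|g(v)|\ge1-B^{-7}\}$. For $v\in V$, the function
$c_ye^{ivy}$ is within $(2B^{-7})^{1/2}$ of a unimodular constant in
$L^2(P)$. If $v$ is a difference of two points of $V$, then $e^{ivy}$ is
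within $2(2B^{-7})^{1/2}$ of a constant. The left side of (\ref{var}) is
then at most $32B^{-7}$. So for $B>128$ and branching $j$, no difference of
points of $V$ lies in $[B^{j-1},B^j]$.

Cover $V$ by $B$ intervals of length $B^{k-1}$, and refine the cover for
$j=k-1,\dots,0$. The part of $V$ in an interval of length $B^j$ is covered
by one interval of length $B^{j-1}$ if $j$ is branching, and by $B$ such
intervals otherwise. It follows that $V$ has measure at most $MB^{-k_1}$.
Outside $V$ we have $|g|^q\le e^{-B}$. Since $M/q\le T\le M$, the mean of
$|g|^q$ over $[0,T]$ is at most
$$qB^{-k_1}+e^{-B}\le2B^8B^{-k_1}.$$
By (\ref{k1}) this is at most $B^9e^{-H/\beta}$ for large $B$. \fin

Next we set up the oscillatory sums along lines. Let $\mu$ be a finite
measure on $E$. Fix $N\ge2$, put $w(v)=(1+|v|)^{-N}$, and take $k,B,M,q$ as
in Lemma~\ref{osc}. Let $\delta>0$, $W=M\delta$ and $1\le|\theta|\le4$.

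A pair $(f,\chi)$ is \emph{admissible} if $f$ is a Borel function with
$|f|\le1$, and $\chi$ is a smooth function with $|\chi^{(j)}|\le w$ for all
$j\ge0$. For an interval $J\subseteq[0,1)$ with left endpoint $y_J$, and
with $u=u(p,\ell)$, define
\begin{align*}
F_J(\ell)&=\int_{J\times\R}f(y)\,e^{i\theta u/\delta}\chi(u/W)\,d\mu(p),\\
U_J(\ell)&=\int_{J\times\R}w(u/W)\,d\mu(p).
\end{align*}
Thus $U_J$ is the mass near the line, and $|F_J|\le U_J$. We omit the index
when $J=[0,1)$. Intervals with $\mu(J\times\R)=0$ are ignored, so that
always $U_J>0$.

\begin{lemma}\label{shift}
Suppose that $u(p,\ell')=u(p,\ell)+h_0+h_1(y-y_J)/|J|$ for all $p$. Put
$\Delta=4|h_1|/\delta+(|h_0|+|h_1|)/W$. Then
$e^{-N\Delta}\le U_J(\ell')/U_J(\ell)\le e^{N\Delta}$, and
$$F_J(\ell')=e^{i\theta h_0/\delta}
\Big(F_J(\ell)+\sum_mc_mF_J^{(m)}(\ell)\Big).$$
Here the $F_J^{(m)}$ come from admissible pairs that do not depend on
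$\ell,h_0,h_1$. The $c_m$ do not depend on $\ell$, and are dominated by the
non-constant terms in the power series of
$e^{4|h_1|/\delta}e^{|h_0|/W}e^{|h_1|/W}$. In particular
$\sum|c_m|\le e^\Delta-1$.
\end{lemma}

\pf The first claim holds because $\log w$ is $N$-Lipschitz. For the
second, put $g=(y-y_J)/|J|\in[0,1]$. Taylor's formula shows that
$e^{i\theta h_1g/\delta}\chi((u+h_0+h_1g)/W)$ equals
$$\sum_{j,l,n\ge0}\frac{(i\theta h_1/\delta)^j(h_0/W)^l(h_1/W)^n}
{j!\,l!\,n!}\;g^{j+n}\,\chi^{(l+n)}(u/W).$$
The pairs $(fg^{j+n}\mathbf1_J,\chi^{(l+n)})$ are admissible. \fin

The next lemma says that $|F|$ is comparable to $U$ for very few lines.

\begin{lemma}\label{key}
Let $E$ satisfy {\rm TFC}$(\beta)$ over $\Lambda$, let $\mu$ be an
$s$-Frostman measure on $E$, and let $\Lambda_*\subset\Lambda$ be a compact
interval. For every $\eps>0$ we can choose $N$, $k$ and $B$ such that for
all small $\delta$, all $\theta$ and all admissible pairs,
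$$\int_{\R\times\Lambda_0}|F|^qU^{\alpha-q}\,d\ell
\le\delta^{1+s/\beta-\eps}.$$
Here $\Lambda_0$ is the closed $\delta$-neighbourhood of $\Lambda_*$.
\end{lemma}

\pf Choose $\kappa\in(0,1)$ with $\kappa s/\beta<\eps/3$. Choose $k$ with
$10/k<\eps/3$, and let $N=2+s/\kappa$. Take $B\ge e^{N+13}$ so large that
$M^{1/(\beta q)}\le2$ and that Lemma~\ref{osc} holds with $C_1=2C_0$.
Constants $C$ may depend on these choices, but not on $\delta$.

Define $n_0$ by $\delta^{1-\kappa}\le M^{-n_0}<M\delta^{1-\kappa}$. Put
$T_n=\delta M^{n+1}/q$, and let $\Lambda_{n+1}$ be the closed
$T_n$-neighbourhood of $\Lambda_n$. Since
$\sum_{n<n_0}T_n\le C\delta^\kappa$, we have $\Lambda_{n_0}\subset\Lambda$
for small $\delta$. For an $M$-adic interval $J$ of level $n\le n_0$ put
$$\mathcal N(J)=\sup\int_{\R\times\Lambda_n}|F_J|^qU_J^{\alpha-q}\,d\ell,$$
where the supremum is over all admissible pairs.

\smallskip
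\emph{The last level.} Let $J$ have level $n_0$. Cut $J\times\R$ into
squares of side $|J|\ge W$, and use the decay of $w$. This gives
$U_J\le C|J|^s$. Also
$\int_{\R\times\Lambda}U_J\,d\ell\le C\delta\mu(J\times\R)$. Since
$|F_J|\le U_J$,
\begin{equation}\label{leaves}
\mathcal N(J)\le\int_{\R\times\Lambda}U_J^\alpha\,d\ell
\le C\delta^{1+(1-\kappa)s/\beta}\mu(J\times\R).
\end{equation}

\smallskip
\emph{One step.} Let $I$ have level $n<n_0$. Let $J$ range over its $M$
children, and put $\Sigma=\sum_J\mathcal N(J)$. We claim that
\begin{equation}\label{step}
\mathcal N(I)\le B^{10}\Sigma+C\delta^{1+s/\beta}\mu(I\times\R).
\end{equation}
For $0\le\tau\le T_n$ let $\ell_\tau=(x+\tau y_I,\lambda-\tau)$. Then
$$u(p,\ell_\tau)=u(p,\ell)+\tau(y-y_I).$$
For $y\in I$ the offset changes by at most $T_n|I|=W/q$. Hence
$U_I(\ell_\tau)^{\alpha-q}\le e^NU_I(\ell)^{\alpha-q}$. The map
$\ell\mapsto\ell_\tau$ is a translation, and the image of
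$\R\times\Lambda_{n+1}$ contains $\R\times\Lambda_n$. Consequently
\begin{equation}\label{avg}
\int_{\R\times\Lambda_n}|F_I|^qU_I^{\alpha-q}\,d\ell
\le e^N\|F_I(\ell_\tau)\|^q,
\end{equation}
where $\|\cdot\|$ is the $L^q$ norm on
$\R\times\Lambda_{n+1}\times[0,T_n]$ for the measure
$U_I(\ell)^{\alpha-q}\,d\ell\,d\tau/T_n$.

For a child $J$, Lemma~\ref{shift} applies with $h_0=\tau(y_J-y_I)$,
$h_1=\tau|J|\le\delta/q$ and $\Delta\le5/q$. It gives
$$F_I(\ell_\tau)=\sum_Je^{i\theta\tau(y_J-y_I)/\delta}
\big(F_J(\ell)+R_J(\ell,\tau)\big).$$
By Minkowski's inequality the remainders satisfy, for each $\tau$,
\begin{equation}\label{rem}
\int_{\R\times\Lambda_{n+1}}|R_J|^qU_J^{\alpha-q}\,d\ell
\le(6/q)^q\mathcal N(J).
\end{equation}
Call $J$ \emph{near} to $\ell$ if
$\mu\{p:y\in J,\ |u(p,\ell)|\le|J|\}>0$, and \emph{far} otherwise. Write
$F_I(\ell_\tau)=S_1+S_2+S_3$. Here $S_1$ collects the terms $F_J$ with $J$
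near, $S_2$ collects all remainders, and $S_3$ collects the terms $F_J$
with $J$ far.

For fixed $\ell$, let $Y$ consist of the numbers $(y_J-y_I)/|I|$ with $J$
near. Apply the TFC to intervals of length $B^{-j}|I|$, with
$\varrho=B^{-j-1}|I|\ge|J|$. This shows that $Y$ satisfies the hypothesis
of Lemma~\ref{osc}. The variable $v=\theta\tau|I|/\delta$ runs from $0$ to
$\theta M/q$. Applying that lemma with $U=U_I(\ell)$ and integrating over
$\ell$, we get
$$\|S_1\|^q\le B^9\Sigma.$$

For $S_2$ we use Lemma~\ref{jensen}, with $H\le\log M$, and (\ref{rem}):
$$\|S_2\|\le M^{1/(\beta q)}(6/q)\Sigma^{1/q}\le(12/q)\Sigma^{1/q}.$$
Hence $\|S_1+S_2\|^q\le e^{12}B^9\Sigma$.

For $S_3$, let $U'(\ell)$ be the part of the integral $U_I(\ell)$ over
$|u|>\delta^{1-\kappa}$. Then $|S_3|\le U'\le U_I$. Moreover
$U'\le C\delta^{\kappa N}\le C\delta^s$, and $U'$ has integral at most
$C\delta\mu(I\times\R)$ over $\R\times\Lambda$. Thus
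$$\|S_3\|^q\le\int_{\R\times\Lambda}(U')^\alpha\,d\ell
\le C\delta^{1+s/\beta}\mu(I\times\R).$$

For $a,b\ge0$ we have $(a+b)^q\le e\,a^q+(q+1)^qb^q$. Inserting the three
bounds in (\ref{avg}) and using $B\ge e^{N+13}$, we obtain (\ref{step}).

\smallskip
\emph{Iteration.} Since $B^{10n_0}\le\delta^{-10/k}$, the estimates
(\ref{leaves}) and (\ref{step}) give
$$\mathcal N([0,1))\le C\delta^{-10/k}
\big(\delta^{1+(1-\kappa)s/\beta}+n_0\delta^{1+s/\beta}\big).$$
For small $\delta$ this is at most $\delta^{1+s/\beta-\eps}$. \fin

Fix a real even Schwartz function $\varphi$ whose Fourier transform
$\int\varphi(v)e^{-i\xi v}dv$ equals $1$ for $|\xi|\le1$ and $0$ for
$|\xi|\ge2$. Put
$$\varphi_\delta(v)=\delta^{-1}\varphi(v/\delta),\qquad
\psi_\delta=\varphi_{\delta/2}-\varphi_\delta.$$
We can now state the incidence theorem.

\begin{theorem}\label{inc}
Let $E$ satisfy {\rm TFC}$(\beta)$ over $\Lambda$, and let $\mu$ be an
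$s$-Frostman measure on $E$. Let $\sigma$ be a $t$-Frostman measure on
$\R\times\Lambda_*$, where $\Lambda_*\subset\Lambda$ is a compact interval.
Suppose that
$$\gamma:=\frac{s-1}\beta+t-2>0.$$
Then the image $\omega$ of $\mu\times\sigma$ under $u$ satisfies
$$\|\omega*\psi_\delta\|_\infty\le C\delta^c
\qquad(\delta=1,\tfrac12,\tfrac14,\dots).$$
The constants $C,c>0$ depend on $\sigma$ only through $t$, $\Lambda_*$ and
the Frostman constant.
\end{theorem}

\pf Apply Lemma~\ref{key} with $\eps=\gamma/2$, and let $\delta$ be small.
We first replace Lebesgue measure by $\sigma$. Write
$G=|F|^qU^{\alpha-q}$. For $h\in[0,\delta]^2$, Lemma~\ref{shift} and
Jensen's inequality give
$$G(\ell)\le C\sum_mc_m^*G^{(m)}(\ell+h).$$
Here the $G^{(m)}$ come from admissible pairs, and $(c_m^*)$ is a fixed
summable sequence. Average over $h$ and integrate against $\sigma$. Since
$\sigma(B(\ell,2\delta))\le C\delta^t$, Lemma~\ref{key} yields
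$\int G\,d\sigma\le C\delta^{t-2}\delta^{1+s/\beta-\gamma/2}$, that is,
\begin{equation}\label{sigma}
\int|F/\delta|^q(U/\delta)^{\alpha-q}\,d\sigma\le C\delta^{\gamma/2}.
\end{equation}

Let $D(\delta)=\|\omega*\varphi_\delta\|_\infty$. Choose a non-negative
Schwartz function $\varphi^+$ with spectrum in $[-1,1]$ that is positive on
$[-1,1]$. Then
$\omega*\varphi^+_\delta=\omega*\varphi_\delta*\varphi^+_\delta$. So every
interval of length $\delta$ has $\omega$-measure at most
$C\delta D(\delta)$, and hence $\int(U/\delta)\,d\sigma\le CD(\delta)$. By
H\"older's inequality and (\ref{sigma}), with $c=\gamma/(2q)$,
\begin{equation}\label{holder}
\int|F/\delta|\,d\sigma
\le C\delta^c\Big(\int(U/\delta)^{\frac{q-\alpha}{q-1}}d\sigma\Big)^{1-1/q}
\le C\delta^c(1+D(\delta)).
\end{equation}

The spectrum of $\psi_1$ lies in $1\le|\xi|\le4$. A smooth partition of
unity on the Fourier side gives a finite sum
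$$\psi_\delta(u)=\delta^{-1}\sum_je^{i\theta_ju/\delta}\chi_j(u/W).$$
Here $1\le|\theta_j|\le4$, and the $\chi_j$ are Schwartz functions with
spectrum in $[-\frac12,\frac12]$ that do not depend on $\delta$. Such a
function satisfies $|\chi_j^{(n)}|\le Cw$ uniformly in $n$, as one sees by
integrating by parts $\lceil N\rceil$ times. So (\ref{holder}) bounds
$|\omega*\psi_\delta(0)|$. Translating $\sigma$ in the $x$-direction gives
the same bound at every point:
$$\|\omega*\psi_\delta\|_\infty\le C\delta^c(1+D(\delta)).$$
In particular $1+D(\delta/2)\le(1+C\delta^c)(1+D(\delta))$. Thus $D$ is
bounded along the dyadic numbers, and the theorem follows. \fin

\section{Finding an interval}\label{sec:interval}

Theorem~\ref{inc} is uniform in the family of lines. We may therefore apply
it to the worst line of each slope.

\begin{lemma}\label{interval}
Let $E$ satisfy {\rm TFC}$(\beta)$ over
$\Lambda\subseteq(\frac12,2)$, and let $\mu$ be an $s$-Frostman measure on
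$E$. Let $\mu_2$ be an $s_2$-Frostman measure on $\R$, and let $\vartheta$
be an $\eta$-Frostman measure on a compact subinterval of $\Lambda$.
Suppose that
\begin{equation}\label{cond}
\frac{s-1}\beta+s_2+\eta>2.
\end{equation}
Then for $\vartheta$-almost every $\lambda$, the image $\omega_\lambda$ of
$\mu\times\mu_2$ under $(y,z,y_2)\mapsto z-\lambda(y+y_2)$ has a continuous
density. In particular its support contains an interval.
\end{lemma}

\pf Fix a dyadic $\delta$. Let $x(\lambda)$ be the first rational, in a
fixed enumeration, at which $|\omega_\lambda*\psi_\delta|$ is at least half
its supremum. Split $\vartheta=\vartheta_++\vartheta_-$ according to the
sign of $\omega_\lambda*\psi_\delta(x(\lambda))$. Let $\sigma_\pm$ be the
image of $\vartheta_\pm\times\mu_2$ under
$$(\lambda,y_2)\mapsto(x(\lambda)+\lambda y_2,\lambda).$$
A ball of radius $\varrho$ confines $\lambda$ to an interval of length
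$2\varrho$, and then confines $y_2$ to an interval of length $4\varrho$. So
$\sigma_\pm$ is zero or $(\eta+s_2)$-Frostman, with a constant independent
of $\delta$. The corresponding measure $\omega$ of Theorem~\ref{inc}
satisfies
$$\omega*\psi_\delta(0)=
\int\omega_\lambda*\psi_\delta(x(\lambda))\,d\vartheta_\pm(\lambda).$$
It follows that
$\int\|\omega_\lambda*\psi_\delta\|_\infty\,d\vartheta\le C\delta^c$. Hence
$\sum_j\|\omega_\lambda*\psi_{2^{-j}}\|_\infty<\infty$ for
$\vartheta$-almost every $\lambda$. For such $\lambda$ the series
$\omega_\lambda*\varphi_1+\sum_{j\ge0}\omega_\lambda*\psi_{2^{-j}}$
converges uniformly, and its sum is a density of $\omega_\lambda$. \fin

To reach the Palis threshold we need fibres of the expected dimension at
every scale. The obstacle is that a piece of $A$ may resemble a piece of
$\lambda K$. In the non-lattice case we avoid this by changing the scale of
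$K$ at random from time to time.

\begin{lemma}\label{steer}
Let $K$ be normalized and non-lattice, and let $r,D_1,D_2,d_1,d_2$ be as in
Lemma~\ref{split}. Let $A$ be a compact set carrying an $a'$-Frostman
measure $\nu$. Let $a''>\dimA A$ be such that $b:=a''+d_1-1>0$. For every
sufficiently small $\eps>0$ there are
\begin{itemize}
\item an open interval $\Lambda\subseteq(\frac12,2)$ containing $1$, and a
set $E\subset[0,1)\times A$ that satisfies {\rm TFC}$(b+\eps)$ over
$\Lambda$,
\item an $(a'+d_1-2\eps)$-Frostman measure $\mu$ on $E$,
\item a $(d_2-\eps)$-Frostman measure $\mu_2$ on $\R$,
\end{itemize}
such that $y+y_2\in K$ whenever $(y,z)\in E$ and $y_2$ is in the support of
$\mu_2$.
\end{lemma}

\pf Let $L$ be large, put $\rho=r^L$, and write $D_i$ for $D_i^{(L)}$.
Constants $C$ do not depend on $L$, while $c_L$ and $C_L$ may. Let $\cI_n$
be the family of half-open dyadic intervals that meet $A$ and have length
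in $(\rho^n/2,\rho^n]$. Write $z_I$ for the left endpoint of $I$, and
$I_n(z)$ for the member of $\cI_n$ that contains $z$.

\smallskip
\emph{Step 1: good digits.} Fix $I\in\cI_n$. Consider the pairs $(I',e)$
with $I'\in\cI_{n+1}$, $I'\subset I$ and $e\in D_1$. For $\tau\in[1,2]$
define
$$v_\tau(I',e)=\rho^{-n}z_{I'}-\tau e.$$
Let $n_\tau(I',e)$ be the number of pairs whose value is within $\rho$ of
$v_\tau(I',e)$. The points $(e,\rho^{-n}z_{I'})$ form a set of diameter at
most $2$. By (\ref{digits}) and the choice of $a''$, a ball of radius
$\varrho\ge\rho$ contains at most $C(\varrho/\rho)^{1+b}$ of them. Two
points at distance $\varrho$ have values within $\rho$ of each other for a
set of $\tau$ of measure at most $C\rho/\varrho$. Summing over dyadic
$\varrho$, we find for every pair that
$$\int_1^2n_\tau(I',e)\,d\tau\le C\rho^{-b}.$$

Call a pair \emph{light} if $n_\tau(I',e)\le L\rho^{-b}$. Call $I'$
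\emph{good} for $\tau$ if $(I',e)$ is light for at least half of the
$e\in D_1$. By Markov's inequality, for every $I'$,
\begin{equation}\label{good}
{\rm Leb}\{\tau\in[1,2]: I'\text{ is not good for }\tau\}\le C/L.
\end{equation}
Fix $e_0\in D_1$. If $I'$ is good, let $G_\tau(I')$ be the set of $e$ for
which $(I',e)$ is light. Otherwise let $G_\tau(I')=\{e_0\}$. Then for each
$I$ and $\tau$, and each interval $V$ of length $\rho$,
\begin{equation}\label{thin}
\#\{(I',e): e\in G_\tau(I'),\ v_\tau(I',e)\in V\}\le L\rho^{-b}+3.
\end{equation}
Indeed, $V$ contains the values of at most $L\rho^{-b}$ light pairs, and of
at most three pairs with digit $e_0$.

\smallskip
\emph{Step 2: changing the scale.} Since $K$ is non-lattice, every
sufficiently small positive number is approximated, with relative error at
most $\rho/2$, by the ratio of a composition of maps from $\Phi$. Choose
$m_0$ such that this holds for all positive numbers up to $4\rho^{m_0}$.
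Then choose $m_1$ with $m_1/(m_0+m_1)>1-\eps/2$. Divide the integers
$n\ge0$ into consecutive \emph{rounds} of length $m_0+m_1$. The first $m_0$
integers of each round are \emph{idle}, and the others are \emph{active}.

Let numbers $\tau_0,\tau_1,\ldots\in[1,2]$ be given. We form an infinite
composition of maps. In round $j$ we first take one fixed composition of
maps from $\Phi$. Then, for each active $n$ of the round, we take a map
$y\mapsto\rho y+e_n+e_n'$ with $e_n\in D_1$ and $e_n'\in D_2$. Let $R_n$ be
the product of the ratios of all maps preceding the map with index $n$. By
the choice of $m_0$, the fixed compositions can be selected successively so
that
\begin{equation}\label{ratio}
|R_n-\tau_j\rho^n|\le\rho^{n+1}\qquad\text{for all active $n$ in round $j$.}
\end{equation}
The infinite composition determines a point $y+y_2$ of $K$, where
$$y=\sum_{n\text{ active}}R_ne_n,\qquad
y_2=y_0+\sum_{n\text{ active}}R_ne_n',$$
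and $y_0$ does not depend on the digits. All translation parts are
non-negative, so $y\in[0,\frac12]$. The terms with index at least $n$
contribute at most $C\rho^n$. By Lemma~\ref{split}(2), digit sequences that
first differ at $n$ give values of $y$, or of $y_2$, at least $c_L\rho^n$
apart.

Let $\mu_2$ be the law of $y_2$ for independent uniform digits $e_n'$. It
is Frostman with exponent $d_2m_1/(m_0+m_1)\ge d_2-\eps$.

\smallskip
\emph{Step 3: the thin fibre condition.} Let $E$ be the set of points
$(y,z)$ such that $z\in A$ and $e_n\in G_{\tau_j}(I_{n+1}(z))$ for every
round $j$ and every active $n$ in it. A \emph{cell} of level $n$ is a
subset of $E$ obtained by fixing $I_n(z)$ and the digits with index less
than $n$. It has diameter at most $C\rho^n$. A ball of radius $\rho^n$
meets at most $C_L$ cells of level $n$.

Put $\Lambda=(1-\rho,1+\rho)$, and fix $\ell\in\R\times\Lambda$. Let $Q$ be
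a cell of level $n$, with $n$ active in round $j$. By (\ref{ratio}), on the
subcell of level $n+1$ given by $(I',e)$ we have
$$u(p,\ell)={\rm const}(Q,\ell)+\rho^nv_{\tau_j}(I',e)+O(\rho^{n+1}),$$
with an absolute implied constant. By (\ref{thin}), at most $CL\rho^{-b}$
subcells contain a point with $|u|\le\rho^{n+1}$. If $n$ is idle, then $y$
varies by $O(\rho^{n+1})$ on $Q$, and there are at most $C$ such subcells.
By induction, at most $(CL\rho^{-b})^{n'-n}$ cells of level $n'\ge n$ in
$Q$ contain a point with $|u|\le\rho^{n'}$.

Given $J$ and $\varrho\le|J|\le1$, choose $n$ and $n'$ with
$\rho^{n+1}<|J|\le\rho^n$ and $\rho^{n'+1}<\varrho\le\rho^{n'}$. The points
of $E$ with $y\in J$ and $|u|\le\varrho$ lie in at most $C_L$ cells of
level $n$. The previous count therefore gives the TFC with exponent
$b+\log(CL)/\log(1/\rho)$. For large $L$ this is at most $b+\eps$.

\smallskip
\emph{Step 4: the measure.} Choose the $\tau_j$ independently and uniformly
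in $[1,2]$. Call $n$ \emph{good for $z$} if $n$ is active, in round $j$
say, and $I_{n+1}(z)$ is good for $\tau_j$. For fixed $z$, the numbers of
good $n$ in different rounds are independent and bounded. By (\ref{good}),
each has mean at least $(1-C/L)m_1$. Take $L$ so large that $C/L<\eps/2$.
By the strong law of large numbers and Fubini's theorem, we can fix
$(\tau_j)$ so that for $\nu$-almost every $z$ the good $n$ have lower
density larger than $1-\eps$.

Restrict $\nu$ to a set of positive measure on which, for all $n$ beyond a
fixed bound, at least $(1-\eps)n$ of the integers less than $n$ are good.
Draw $z$ from this measure. Then draw the digits $e_n$ independently and
uniformly from the sets $G_{\tau_j}(I_{n+1}(z))$. This defines a measure
$\mu$ on $E$. For large $n$, a cell of level $n$ has measure at most
$$C\rho^{a'n}(2\rho^{d_1})^{(1-\eps)n}.$$
For large $L$ this is at most $C\rho^{(a'+d_1-2\eps)n}$, which gives the
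Frostman bound. \fin

\begin{theorem}\label{main}
Let $K\subset\R$ be a self-similar set, and let $A\subseteq\R$ be a
non-empty Borel set. Put $d=\dim K$, $a=\dim A$ and $a^*=\dimA A$.
\begin{enumerate}
\item If $K$ is non-lattice, then
$$\dim\cE(A,K)\le2-a^*-d+2\sqrt{a^*-a}.$$
In particular, if $a=a^*$ and $a+d>1$, then $A-\lambda K$ contains an
interval for all $\lambda$ outside a set of dimension at most $2-a-d<1$.
\item For every $K$,
$$\dim\cE(A,K)\le1-d+2\sqrt{1-a}.$$
In particular, if $a>1-d^2/4$, then $A-\lambda K$ contains an interval for
almost every $\lambda$.
\end{enumerate}
\end{theorem}

\pf We prove both parts together, with the convention that $a^*$ stands for
$1$ in part (2). Suppose that the bound fails. Then $a>0$, and there are
$b_0>0$ and $\eta$ with
\begin{equation}\label{b0}
2-a^*-d+b_0+\frac{a^*-a}{b_0}<\eta<\dim\cE(A,K).
\end{equation}
Indeed, take $b_0=\sqrt{a^*-a}$ if $a<a^*$, and a small $b_0$ otherwise.
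Put
$$d_1^\circ=1-a^*+b_0,\qquad d_2^\circ=d-d_1^\circ.$$
Both numbers are positive; for the second this follows from (\ref{b0}) and
$\eta<1$. Now (\ref{b0}) can be rewritten as
\begin{equation}\label{limit}
\frac{a+d_1^\circ-1}{b_0}+d_2^\circ+\eta>2.
\end{equation}

Take $a'<a$ close to $a$, and a compact set $A'\subseteq A$ carrying an
$a'$-Frostman measure $\nu$. The set $\cE(A',K)$ contains $\cE(A,K)$. It is
a $G_\delta$ set, because for each interval $I$ with rational endpoints the
condition $I\not\subseteq A'-\lambda K$ is open in $\lambda$. So it carries
an $\eta$-Frostman measure $\vartheta$. Choose $\lambda_0\ne0$ in the
support of $\vartheta$. Replacing $K$ by $\lambda_0K$, we may assume that
$\lambda_0=1$. Normalize $K$ as in Subsection~\ref{sub:high}, and apply
Lemma~\ref{split} with $d_i$ close to $d_i^\circ$.

In part (1), apply Lemma~\ref{steer} to $A'$, with $a''>a^*$ close to $a^*$
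and $\eps$ small. In part (2), take $\Lambda=(\frac12,2)$ and
$E=K_1\times A'$, with $\beta=d_1$. There we let $\mu=\mu_1\times\nu$,
where $\mu_1$ and $\mu_2$ are the natural measures on $K_1$ and $K_2$.

In both cases the exponents $\beta$, $s$ and $s_2$ are as close as we wish
to $b_0$, $a+d_1^\circ$ and $d_2^\circ$. So (\ref{limit}) implies
(\ref{cond}). Moreover, the measures $\omega_\lambda$ of
Lemma~\ref{interval} are supported in the compact sets $A'-\lambda K$. The
restriction of $\vartheta$ to a compact subinterval of $\Lambda$ with $1$
in its interior is non-zero. By Lemma~\ref{interval}, $A'-\lambda K$
contains an interval for almost every $\lambda$ with respect to this
restriction. This is impossible, since $\vartheta$ is carried by
$\cE(A',K)$. \fin

By Proposition~\ref{lower}, the bound $1-d$ that we obtain for $a=1$ is
best possible for every $K$.

If $A$ is Ahlfors regular, part (1) also applies to all pairs
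$(A\cap I,\phi(K))$, where $I$ is an open rational interval meeting $A$ and
$\phi$ is a composition of maps from $\Phi$. There are countably many such
pairs. So for non-lattice $K$ and $a+d>1$, the set $A-\lambda K$ is even
\emph{the closure of its interior} for all $\lambda$ outside a set of
dimension at most $2-a-d$.

\section{Random Cantor sets}\label{sec:random}

For $m$ out of $M$ percolation without extinction, Theorem~\ref{main}
applies to every realization. A general random Cantor set need not be
regular, but it has large regular subsets. No condition on the joint
survival distribution is needed.

\begin{theorem}
Let $F$ be an $M$-adic random Cantor set with an arbitrary joint survival
distribution. Almost surely on $\{F\ne\emptyset\}$, the following holds for
all non-lattice self-similar sets $K$ simultaneously.
\begin{enumerate}
\item If $\dim F+\dim K>1$, then $F-\lambda K$ contains an interval for all
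$\lambda$ outside a set of dimension at most $2-\dim F-\dim K$.
\item If $\dim F+\dim K<1$, then $F-\lambda K$ contains no interval for any
$\lambda$.
\end{enumerate}
\end{theorem}

\pf Part (2) was noted in Subsection~\ref{sub:known}. Let $\bar m$ be the
mean number of surviving subintervals, and let $Z_k$ be the number of
survivors at level $k$. Since $\E Z_k=\bar m^k$, almost surely
$\dim F\le\max(0,\log\bar m/\log M)$. If $\bar m\le1$, part (1) is
therefore vacuous. Suppose that $\bar m>1$. Then $\pi=\bP(F\ne\emptyset)$
is positive, and $Z_k^{1/k}\to\bar m$ almost surely on $\{F\ne\emptyset\}$
by the Kesten--Stigum theorem.

We use the subtree argument of \cite{PD}. Fix $1<m'<\bar m$, and mark each
survivor at level $k$ independently with probability $\pi/2$. For large
$k$, at least $N=\lceil(m')^k\rceil$ survivors are marked with probability
at least $\pi/2$. By induction on the depth, the $k$th order construction
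contains a full $N$-ary tree of any given depth with probability at least
$\pi/2$. By K\"onig's lemma the same holds for infinite depth.

On $\{F\ne\emptyset\}$ the number of survivors tends to infinity, and their
offspring are independent. So almost surely some survivor is the root of
such a tree. The limit set of this tree is an Ahlfors regular subset of $F$
of dimension at least $\log m'/\log M$. Let $m'$ increase to $\bar m$ along
a sequence, and apply Theorem~\ref{main}(1) to these subsets. \fin

\section{Final remarks}

We have shown that the Palis threshold governs the appearance of intervals
as soon as one set is self-similar and non-lattice and the other has equal
Hausdorff and Assouad dimensions. The bound on the exceptional set is the
one that Falconer \cite{F82} obtained for positive measure.

Two cases remain open. If $K$ is a lattice set and $A$ is regular, Step 2
of Lemma~\ref{steer} is not available, and we have only
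Theorem~\ref{main}(2). If $A$ is an arbitrary Borel set, we do not know
what happens for $1-d<\dim A\le1-d^2/4$. We conjecture that for every
self-similar set $K$ and every Borel set $A$ with $\dim A+\dim K>1$, the
difference $A-\lambda K$ contains an interval for almost every $\lambda$.
By Proposition~\ref{tworegular}, a proof will have to use more about $K$
than its regularity.

\begin{thebibliography}{CSWZ}

\bibitem[ARW]{ARW} A. Algom, F. Rodriguez Hertz and Z. Wang, Absolutely
continuous convolutions and projections of fractal measures,
arXiv:2609.36035.

\bibitem[CSWZ]{CSWZ} A. Cohen, P. Shmerkin, H. Wang and D. Zakharov,
Spread-out Furstenberg sets II: general configurations and fractal
restricted projections, arXiv:2610.13682.

\bibitem[DD]{DD} M. Dekking and H. Don, Correlated fractal percolation and
the Palis conjecture, arXiv:0910.5865.

\bibitem[DK]{DK} M. Dekking and B. Kuijvenhoven, Differences of random
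Cantor sets and lower spectral radii, \emph{J. Eur. Math. Soc.} 13 (2011).

\bibitem[DS]{DS} M. Dekking and K. Simon, On the size of the algebraic
difference of two random Cantor sets, \emph{Random Structures Algorithms}
32 (2008).

\bibitem[DJ]{DJ} S. Dyatlov and L. Jin, Dolgopyat's method and the fractal
uncertainty principle, \emph{Anal. PDE} 11 (2018).

\bibitem[F82]{F82} K. Falconer, Hausdorff dimension and the exceptional set
of projections, \emph{Mathematika} 29 (1982).

\bibitem[F89]{F89} K. Falconer, Dimensions and measures of quasi
self-similar sets, \emph{Proc. Amer. Math. Soc.} 106 (1989).

\bibitem[Ma]{Ma} J. Marstrand, Some fundamental geometrical properties of
plane sets of fractional dimensions, \emph{Proc. London Math. Soc.} (3) 4
(1954).

\bibitem[MY]{MY} C. G. Moreira and J.-C. Yoccoz, Stable intersections of
regular Cantor sets with large Hausdorff dimensions, \emph{Ann. of Math.}
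154 (2001).

\bibitem[PD]{PD} A. Pakes and M. Dekking, On family trees and subtrees of
simple branching processes, \emph{J. Theoret. Probab.} 4 (1991).

\bibitem[PT]{PT} J. Palis and F. Takens, \emph{Hyperbolicity and Sensitive
Chaotic Dynamics at Homoclinic Bifurcations}, Cambridge University Press,
1993.

\bibitem[PS]{PS} Y. Peres and P. Shmerkin, Resonance between Cantor sets,
\emph{Ergodic Theory Dynam. Systems} 29 (2009).

\bibitem[Sh]{Sh} P. Shmerkin, On the exceptional set for absolute
continuity of Bernoulli convolutions, \emph{Geom. Funct. Anal.} 24 (2014).

\bibitem[ShSo]{ShSo} P. Shmerkin and B. Solomyak, Absolute continuity of
self-similar measures, their projections and convolutions, \emph{Trans.
Amer. Math. Soc.} 368 (2016).

\bibitem[ShSu]{ShSu} P. Shmerkin and V. Suomala, Spatially independent
martingales, intersections, and applications, \emph{Mem. Amer. Math. Soc.}
251 (2018).

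\bibitem[T]{T} Y. Takahashi, Sums of two self-similar Cantor sets,
\emph{J. Math. Anal. Appl.} 477 (2019).

\end{thebibliography}

\end{document}
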